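\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\S{{\mathbb S}}
\def\Z{{\mathbb Z}}
\def\CM{{\mathcal H}}
\def\Crit{{\rm Crit}}

\begin{document}

\title{Jordan Curves in the Level Sets of Spherical Gaussian Fields and of the Brownian Sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the connected components of the level sets of a large class of non-differentiable Gaussian fields, at all levels simultaneously. For an isotropic field on $\S^2$ with spectral index $\alpha>2$, every component is a point or a Jordan curve, except for at most one bouquet of Jordan curves on each of countably many levels. The same local description holds for the Brownian sheet, which settles the question of whether its level sets contain Jordan arcs. In any dimension, the components are locally connected. The main tool is a lower bound, uniform in the level, on the height of an excursion that crosses a box. On the sphere, for $\alpha\le4$, this bound is sharp up to logarithms and shows that the level curves have finite $p$-variation for $p>3-\alpha/2$. We also show that they have no tangents if $\alpha<4$, and that at a fixed level they contain no rectifiable arc if $\alpha=4$.
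\end{abstract}

\section{Introduction and Overview}

\subsection{Motivations}

Much is known about the size of the level sets of a rough Gaussian field. For isotropic fields on $\S^2$ with angular power spectrum of order $\ell^{-\alpha}$, Lan, Marinucci and Xiao \cite{LMX} proved strong local nondeterminism and found the exact modulus of continuity when $2<\alpha<4$. Their results were then applied to local times \cite{LX} and to the Hausdorff measure of level sets \cite{Lan}. The topology and geometry of level and excursion sets were proposed in \cite{LMX} as a further problem, together with the conjecture that the level curves are not differentiable when $\alpha=4$.

The first difficulty is that it is not clear that there are any level curves. For $\alpha\le4$ the implicit function theorem does not apply. Almost every level set of a planar Lipschitz or continuous Sobolev function is made of points and simple curves \cite{ABC,Nta}, but the proofs use the coarea formula, which needs an integrable gradient. Continuity alone is of no help: the level sets of a Baire-typical continuous function contain no arc at all \cite{Kra,Lev}. The physics literature on contour loops of self-affine surfaces, for instance \cite{KHS}, takes the existence of the loops for granted.

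The question has a long history for the Brownian sheet. Kendall \cite{Ken} showed that the component of the level set through a given point is almost surely that point alone, and Dalang and Walsh \cite{DW} studied the excursions near special points of the level set. Dalang and Mountford proved that a Jordan arc in a level set, if there is one, is nowhere differentiable \cite{DM96}. They constructed Jordan curves in the level sets of additive Brownian motion, using its special structure \cite{DM01}, and later computed the dimension of the boundary of an excursion of the sheet \cite{DM21}. To our knowledge, it has remained open whether the level sets of the sheet contain any Jordan arc.

In this paper we answer these questions by a method that uses neither a Markov property nor self-similarity nor positive correlations. It needs only H\"older continuity and a Cameron--Martin space that contains the smooth functions locally.

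\subsection{Background and notation}

Let $T=\sum_{\ell\ge1}T_\ell$ be a centered isotropic Gaussian field on $\S^2$. Here the $T_\ell$ are independent and
\[
\E\big(T_\ell(x)T_\ell(y)\big)=\frac{2\ell+1}{4\pi}\,C_\ell\,P_\ell(\langle x,y\rangle),
\]
where $P_\ell$ is the Legendre polynomial. We keep the assumption of \cite{LMX}.

\bigskip
\noindent{\bf Condition (A)}: There are $\alpha>2$ and $c_0\ge1$ such that $c_0^{-1}\ell^{-\alpha}\le C_\ell\le c_0\ell^{-\alpha}$ for all $\ell\ge1$.
\bigskip

We work with the continuous version of $T$ and write $H=(\alpha-2)/2$.

Our topological results hold more generally. Let $M$ be either $\S^2$ (in which case $N=2$) or a product of $N\ge2$ open intervals, possibly unbounded. A \emph{box} is a product of nondegenerate compact intervals with rational endpoints, contained in $M$. On $\S^2$, boxes are read in one of three fixed stereographic charts with distinct poles. In either case, any two points lie in the interior of a common box.

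The Cameron--Martin space $\CM$ of a Gaussian field $X$ consists of the functions $h(z)=\E(\xi X(z))$, where $\xi$ belongs to the closed span of the variables $X(z)-\E X(z)$. The norm is $\|h\|=(\E\xi^2)^{1/2}$.

\bigskip
\noindent{\bf Condition (B)}: $X$ is a continuous Gaussian field on $M$, not necessarily centered. For every box $I$ there are $\beta>0$, $C<\infty$ and an integer $k\ge1$ such that
\begin{itemize}
\item[(B1)] $\E\big(X(z)-X(z')\big)^2\le C|z-z'|^{\beta}$ for all $z,z'\in I$;
\item[(B2)] every function in $C^k(I)$ is the restriction of an element of $\CM$.
\end{itemize}

Condition (A) implies Condition (B), by Lemma \ref{bump} below. Condition (B) also holds for the Brownian sheet on $(0,\infty)^N$, whose Cameron--Martin space contains the compactly supported $C^N$ functions. It holds as well for every stationary field that satisfies (B1) and has a spectral density bounded below by a multiple of a negative power of $1+|\xi|$.

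We write $Z_u=\{z\in M:X(z)=u\}$, and we call the components of $M\setminus Z_u$ the \emph{excursions} from the level $u$. Suppose that a pair of opposite faces of a box $I$ has been chosen. A connected subset of $I$ \emph{crosses} $I$ if it meets both faces. A \emph{ridge} of $I$ at level $u$ is a component of $I\setminus Z_u$ that crosses $I$. Its \emph{height} is the supremum of $|X-u|$ over it.

A \emph{continuum} is a compact connected set. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Statement of the Main Results}

The first result says that there are no flat ridges, at any level.

\begin{theorem}\label{ridge}
Assume Condition (B), and fix a box $I$ and a pair of opposite faces. Let $\varrho$ be the infimum of the heights of all ridges of $I$, at all levels. Let $n(u)$ be the number of ridges at level $u$. There are $c,C>0$ such that, for all $t\ge1$,
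\[
\P(\varrho<1/t)+\P\Big(\sup_{u\in\R}n(u)>t\Big)\le C\exp(-t^{c}).
\]
\end{theorem}

From it we obtain our main theorem.

\begin{theorem}\label{top}
Assume Condition (B). With probability one, the following hold simultaneously for all $u\in\R$.
\begin{itemize}
\item[(i).] Every component of $Z_u$, and the closure of every excursion from $u$, is locally connected. For each $\delta>0$, a compact set meets only finitely many components of $Z_u$, and only finitely many excursions from $u$, of diameter larger than $\delta$.
\item[(ii).] Let $N=2$. With at most one exception on the level $u$, every point of a nondegenerate component $K$ of $Z_u$ has a neighbourhood in $K$ homeomorphic to $\R$.
\end{itemize}
The exception in (ii) occurs for at most countably many levels, and for a prescribed level it occurs with probability zero.
\end{theorem}

A \emph{bouquet} is a union of Jordan curves that have one common point and are otherwise disjoint. We require that the curves be finite in number, or form a sequence with diameters tending to zero.

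\begin{corollary}\label{cor}
\begin{itemize}
\item[(i).] Under Condition (A), almost surely, every component of every level set of $T$ is a point, a Jordan curve or a bouquet. Each level contains at most one bouquet of two or more curves, and only countably many levels contain one. A prescribed level almost surely contains none.
\item[(ii).] Let $X$ be the Brownian sheet on $(0,\infty)^2$, and fix $u$. Almost surely, every component of $Z_u$ is a point, a Jordan curve or a properly embedded line, and not all components are points. The outer boundary of every relatively compact excursion is a Jordan curve.
\item[(iii).] Let $f$ be any H\"older continuous function on $\S^2$, and let $m\ge1$. There are functions $g$ of arbitrarily small $C^m$ norm such that every component of every level set of $f+g$ is a point, a Jordan curve or a bouquet.
\end{itemize}
\end{corollary}

For spherical fields we can be quantitative. Recall that a curve has finite $p$-variation if and only if it has a parametrization that is H\"older continuous of order $1/p$.

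\begin{theorem}\label{geo}
Assume Condition (A) with $2<\alpha\le4$. There is a constant $\kappa$ such that, with probability one, the following hold.
\begin{itemize}
\item[(i).] There is $r_0>0$ such that every excursion $U$ of diameter $r<r_0$, from any level $u$, satisfies
\[
r^{H}|\log r|^{-\kappa}\le\sup_{U}|T-u|\le r^{H}|\log r|^{\kappa}
\]
and contains a spherical cap of radius $r|\log r|^{-\kappa}$.
\item[(ii).] Every Jordan curve contained in a level set has finite $p$-variation for all $p>2-H$.
\end{itemize}
\end{theorem}

Say that $Z_u$ has a \emph{half-tangent} at $z\in Z_u$ if, in a chart, there is a unit vector $\tau$ with ${\rm dist}(z+r\tau,Z_u)=o(r)$ as $r\downarrow0$. This is the case whenever an arc of $Z_u$ has a tangent at $z$.

\begin{theorem}\label{tan}
Assume Condition (A).
\begin{itemize}
\item[(i).] If $2<\alpha<4$, then almost surely no level set has a half-tangent at any point.
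\item[(ii).] If $\alpha=4$ and $u$ is fixed, then almost surely the points where $Z_u$ has a half-tangent form a set of zero length. In particular, $Z_u$ contains no rectifiable arc.
\end{itemize}
\end{theorem}

We add some comments.

\begin{itemize}
\item At $\alpha=4$, the level curves at a fixed level have finite $p$-variation for every $p>1$, while each of their subarcs has infinite length. This confirms the conjecture of \cite{LMX}. Part (i) of Theorem \ref{tan} is a spherical counterpart of \cite{DM96}.

\item Condition (B2) cannot simply be dropped. If $B$ is a Brownian motion, the field $X(s,t)=B(s)$ satisfies (B1), but at some levels it has infinitely many ridges in the $t$ direction.

\item Corollary \ref{cor}(iii) is a topological analogue, for H\"older functions, of the density of Morse functions.

\item We do not prove that a bouquet has at most two loops. Nor do we determine the dimension of an individual curve when $\alpha<4$; Theorem \ref{geo} gives only the upper bound $2-H$.
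\end{itemize}

\subsection{Plan of the Paper}

Section \ref{tools} collects the Gaussian tools. Section \ref{secridge} contains the proof of Theorem \ref{ridge}, which is the core of the paper. In Section \ref{sectop} we deduce Theorem \ref{top} and Corollary \ref{cor}. Theorems \ref{geo} and \ref{tan} are proved in Sections \ref{secgeo} and \ref{sectan}. The classical facts (T1)--(T6) from the theory of continua are stated in the Appendix.

\section{Technical Tools}\label{tools}

\subsection{Shifts along the Cameron--Martin Space}

We shall condition on everything except one Gaussian coordinate, as in the stratification method of \cite{DLS}.

\begin{lemma}\label{line}
Let $h\in\CM$ be nonzero, and let $\mathcal F$ be generated by the values of $X$ on a set where $h$ vanishes. Let $E$ be a universally measurable set of continuous functions. Suppose that, for every $f$, the set $\{s\in\R:f+sh\in E\}$ has Lebesgue measure at most $\lambda$. Then $\P(X\in E\mid\mathcal F)\le\lambda\|h\|$.
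\end{lemma}

\begin{proof}
Write $h(z)=\E(\xi X(z))$ and $X=X'+\xi h/\|h\|^2$. The field $X'$ is independent of $\xi$, and it equals $X$ wherever $h=0$. The density of $\xi/\|h\|^2$ is bounded by $\|h\|$. Conditioning on $X'$ gives the result.
\end{proof}

\subsection{Estimates for the Spherical Field}

Let $d$ be the geodesic distance. Since $1-P_\ell(\cos\theta)\le C\min(1,\ell^2\theta^2)$, Condition (A) gives
\begin{equation}\label{comp}
\E\big(T_\ell(x)-T_\ell(y)\big)^2\le C\ell^{-1-2H}\min\big(1,\ell^2d(x,y)^2\big).
\end{equation}
For $2<\alpha\le4$ we use three results of \cite{LMX}. First, for small $d=d(x,y)$,
\begin{equation}\label{vario}
\E\big(T(x)-T(y)\big)^2\le Cd^{2H}\ \ (\alpha<4),\qquad \E\big(T(x)-T(y)\big)^2\le Cd^{2}|\log d|\ \ (\alpha=4).
\end{equation}
Second, almost surely, for all $x,y$ with $d=d(x,y)$ sufficiently small,
\begin{equation}\label{mod}
|T(x)-T(y)|\le Cd^{H}|\log d|.
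\end{equation}
Third, for all $n$ and all $x_0,\dots,x_n$,
\begin{equation}\label{slnd}
{\rm Var}\big(T(x_0)\mid T(x_1),\dots,T(x_n)\big)\ge c\min_{1\le j\le n}d(x_0,x_j)^{2H}.
\end{equation}

The next lemma plays the role that the spherical bump function plays in \cite{LMX}.

\begin{lemma}\label{bump}
Condition (A) implies Condition (B). Suppose also that $\alpha\le4$, and that $g$ is a $C^2$ function supported in a cap of radius $r\le1$. Then there is $h\in\CM$, equal to $g$ on that cap, with
\[
\|h\|\le Cr^{-H}\sum_{j=0}^2r^j\|\nabla^jg\|_\infty .
\]
\end{lemma}

\begin{proof}
Summing (\ref{comp}) gives (B1). The space $\CM$ consists of the functions with zero integral whose harmonic coefficients satisfy $\|h\|^2=\sum_{\ell,m}|h_{\ell m}|^2/C_\ell<\infty$. This norm is equivalent to the Sobolev norm of order $\alpha/2$. A $C^k$ function on a box, with $k\ge\alpha/2$, has a $C^k$ extension to $\S^2$ with zero integral. This proves (B2).

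For the last claim, let $\Sigma$ denote the sum on the right. The Sobolev norms of $g$ of orders $0$ and $2$ are at most $Cr\Sigma$ and $Cr^{-1}\Sigma$. By interpolation, its norm of order $1+H$ is at most $Cr^{-H}\Sigma$. To make the integral zero, subtract a multiple of a smooth bump of fixed shape centered at the antipodal point. The coefficient needed is $O(r^2\Sigma)$.
\end{proof}

\subsection{Paths and Boxes}\label{shell}

Let $Q$ be a cube of side $r$, and let $3Q$ be the concentric cube of side $3r$. The shell between them is covered by $2N$ boxes of size $r\times3r\times\dots\times3r$, which we call the \emph{shell boxes} of $Q$. A path that starts in $Q$ and leaves $3Q$ has a subpath that crosses one of these boxes in the short direction. To see this, stop the path when it first reaches a face of $3Q$, and keep the part after its last visit to the hyperplane of the corresponding face of $Q$.

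\section{The Height of Ridges: Proof of Theorem \ref{ridge}}\label{secridge}

At a fixed level, and for a ridge through a fixed point, a flat ridge is very unlikely: whenever it advances a little, a small change of the field ahead of it would either stop it or raise it. The difficulty is that there are uncountably many levels and that a ridge may be arbitrarily thin. We overcome it by descending to a scale at which the ridge must contain points of a grid of polynomial size.

For $0\le a<b\le1$ write $S[a,b]=\{z\in[0,1]^N:a\le z_1\le b\}$. All crossings in this section are in the direction of $z_1$.

\begin{proposition}\label{key}
Let $X$ be a continuous Gaussian field on $[0,1]^N$. Suppose that, for some $A\ge1$, $\gamma\in(0,1/2]$ and $k\ge1$:
\begin{itemize}
\item[(a)] $\E\big(X(z)-X(z')\big)^2\le A^2|z-z'|^{4\gamma}$ for all $z,z'$;
\item[(b)] for all $0\le a<b\le1$ there is a nonnegative $h_{a,b}\in\CM$, equal to $0$ on $\{z_1\le a\}$ and to $1$ on $\{z_1\ge b\}$, with $\|h_{a,b}\|\le A(b-a)^{-k}$.
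\end{itemize}
Put $\Lambda=2k+2$, and let $\varrho$ be the infimum of the heights of all ridges of $[0,1]^N$. If $w_0\le1/A$ is a power of $1/5$, then
\[
\P(\varrho<w_0^{\Lambda})\le Ce^{-1/(2w_0)},
\]
where $C$ depends only on $N$, $\gamma$ and $k$.
\end{proposition}

\begin{proof}
We may assume that $w_0$ is small. The hypotheses are also satisfied by $-X$, so it suffices to consider ridges on which $X>u$. Let $L$ be the H\"older seminorm of $X$ of order $\gamma$. By (a), chaining and Gaussian concentration (see \cite{AT}),
\begin{equation}\label{holder}
\P(L>\lambda A)\le Ce^{-c\lambda^2},\qquad\lambda>0.
\end{equation}

Let $w$ be a power of $1/5$. A \emph{$w$-slab} is a set $S[iw,(i+1)w]$ with $i$ an integer. It is the union of five $(w/5)$-slabs, which we call its \emph{parts} and number from left to right. A ridge of a $w$-slab is \emph{flat} if its height is at most $w^\Lambda$.

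\medskip
{\it Step 1: Descent.} Suppose that $[0,1]^N$ has a ridge of height less than $w_0^\Lambda$, at some level $u$. Ridges are relatively open, so this ridge contains a crossing path $\Gamma_0$. A subpath $\Gamma$ of $\Gamma_0$ crosses a $w_0$-slab and lies in a flat ridge of that slab.

If some subpath of $\Gamma$ crosses a part of the slab and lies in a flat ridge of that part, pass to this subpath and this part, and repeat. Each ridge obtained in this way has height at least $\min_{\Gamma_0}X-u>0$, so the procedure stops.

We end with a scale $w\le w_0$, a $w$-slab $S$, a flat ridge $R$ of $S$ at level $u$, and a path $\Gamma\subset R$ crossing $S$, with the following property. Every subpath of $\Gamma$ that crosses a part of $S$ lies in a ridge of that part of height larger than $(w/5)^\Lambda$. Let $D_w$ be the event that such $u,S,R,\Gamma$ exist at scale $w$. It suffices to prove that
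\begin{equation}\label{Dw}
\P(D_w)\le w^{-C}e^{-1/w},
\end{equation}
since we can then sum over $w\le w_0$.

\medskip
{\it Step 2: Reduction to finitely many events.} By (\ref{holder}) and $A\le1/w$, we may work on the event $L\le w^{-2}$. Let $\delta$ be the largest power of $1/5$ with $w^{-2}(\sqrt N\delta)^\gamma\le(w/5)^\Lambda$. The grid $\delta\Z^N$ has at most $w^{-C}$ points in the unit cube.

Let $S_1$ be the union of the first and second parts of $S$, and let $S_2$ be the union of the fourth and fifth. For a grid point $p$ in the left part of $S_i$, define
\[
a_i(p)=\sup\Big\{\min_\sigma X:\ \sigma\hbox{ is a path in }S_i\hbox{ from }p\hbox{ to the right face of }S_i\Big\}.
\]

Suppose that $D_w$ occurs. For $i=1,2$, take a subpath of $\Gamma$ crossing $S_i$, and within it a subpath crossing the left part of $S_i$. The ridge of this part that contains the latter subpath has a point where $X>u+(w/5)^\Lambda$. By the choice of $\delta$, this ridge contains a whole grid cell, and hence a grid point $p_i$. Therefore $p_i\in R$ and $a_i(p_i)>u$.

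Put $\varepsilon=e^{-1/w}$. One possibility is that
\begin{equation}\label{tie}
|a_1(p_1)-a_2(p_2)|\le\varepsilon .
\end{equation}
Otherwise $a_i(p_i)>u+\varepsilon$ for some $i$. In that case choose $v\in X(0)+\varepsilon\Z$ with $u\le v<u+\varepsilon$. The component of $p_i$ in $\{X>v\}\cap S_i$ is contained in $R$, so
\begin{equation}\label{flat}
\begin{array}{c}
\hbox{the component of $p_i$ in $\{X>v\}\cap S_i$ reaches the right face of $S_i$,}\\
\hbox{and $X\le v+w^\Lambda$ on this component.}
\end{array}
\end{equation}
Also $|v-X(0)|\le Cw^{-2}$, because $|v-X(p_i)|\le1$.

There are at most $w^{-C}$ choices of $(S,p_1,p_2)$, and at most $w^{-C}e^{1/w}$ choices of $(S,i,p_i,v-X(0))$. It remains to estimate (\ref{tie}) and (\ref{flat}) for a fixed choice.

\medskip
{\it Step 3: The probability of (\ref{tie}).} Let $S[a,b]$ be the third part of $S$. Adding $sh_{a,b}$ to the field leaves $a_1(p_1)$ unchanged and increases $a_2(p_2)$ by $s$. By Lemma \ref{line}, the probability of (\ref{tie}) is at most
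\[
2\varepsilon A(5/w)^k\le w^{-C}e^{-1/w}.
\]

\medskip
{\it Step 4: The probability of (\ref{flat}).} Let $n=1/w$. Write the right part of $S_i$ as $S[x_0,x_n]$, where $x_j=x_0+jw^2/5$. Let $E_j$ be the event that the component of $p_i$ in $\{X>v\}\cap S_i\cap\{z_1\le x_j\}$ meets $\{z_1=x_j\}$, and that $X\le v+w^\Lambda$ on this component. Then (\ref{flat}) implies $E_1\cap\dots\cap E_n$. The event $E_j$ belongs to the $\sigma$-field $\mathcal F_j$ generated by $X$ on $\{z_1\le x_j\}$.

Let $h=h_{x_{j-1},x_j}$. Adding a multiple of $h$ does not change $X(0)$, so it does not change $v$. Suppose that $f+sh\in E_j$. Then a path on which $f+sh>v$ joins $p_i$ to a point $z$ of $\{z_1=x_j\}$. Let $s'>s+w^\Lambda$. Since $h\ge0$, we have $f+s'h>v$ on the same path. Since $h(z)=1$, we have $(f+s'h)(z)>v+w^\Lambda$. Thus $f+s'h\notin E_j$.

The set $\{s:f+sh\in E_j\}$ therefore has diameter at most $w^\Lambda$, and Lemma \ref{line} gives
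\[
\P(E_j\mid\mathcal F_{j-1})\le w^\Lambda A(5/w^2)^k\le5^kw\le e^{-2}.
\]
Hence (\ref{flat}) has probability at most $e^{-2/w}$. A union bound over the choices in Step 2 proves (\ref{Dw}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ridge}]
Map $I$ affinely onto the unit cube. Condition (B1) gives (a). By (B2) and the closed graph theorem, each $g\in C^k(I)$ has an extension in $\CM$ of norm at most $C\|g\|_{C^k}$. Applying this to smooth step functions of $z_1$ gives (b). The bound on $\varrho$ now follows from Proposition \ref{key}.

Every ridge has a point where $|X-u|>\varrho/2$. It therefore contains the intersection of the cube with the ball of radius $(\varrho/2L)^{1/\gamma}$ around that point. Distinct ridges at the same level are disjoint, so
\[
\sup_un(u)\le C(1+L/\varrho)^{N/\gamma}.
\]
We conclude by (\ref{holder}).
\end{proof}

\section{The Topology of Level Sets: Proof of Theorem \ref{top}}\label{sectop}

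\subsection{Regular Points}

We first need a substitute for critical values. Let $f$ be continuous, and let $I$ be a box. Let $V$ be a finite union of rational open balls contained in the interior of $I$, and let $B_1,B_2$ be rational open balls. Consider the two numbers
\begin{equation}\label{minimax}
\sup_\sigma\min_\sigma f\qquad\hbox{and}\qquad\inf_\sigma\max_\sigma f,
\end{equation}
where $\sigma$ ranges over the paths in $V$ from $B_1$ to $B_2$.

Let $\Crit_f(I)$ be the set of all finite numbers obtained in this way. When $N=2$, we add to it the levels $u$ for which $\{f=u\}\cap I$ contains a simple triod, that is, a homeomorphic image of the letter Y. The set $\Crit_f(I)$ is countable, by Moore's theorem (T5); the same theorem is used for Lipschitz functions in \cite{ABC}. Moreover, $\Crit_f(I)$ increases with $I$ within a chart, and it is translated by $s$ when the constant $s$ is added to $f$ on $I$.

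If $u\notin\Crit_f(I)$, the following \emph{shadowing property} holds.

\begin{quote}
Let $K$ be a continuum in $\{f=u\}\cap{\rm int}\,I$, let $a,b\in K$, and let $\eta>0$. Then each of the sets $\{f>u\}$ and $\{f<u\}$ contains a path that stays within distance $\eta$ of $K$ and passes within distance $\eta$ of both $a$ and $b$.
\end{quote}

Indeed, take a small neighbourhood $V$ of $K$ and small balls $B_1\ni a$, $B_2\ni b$. There are paths from $a$ to $b$ arbitrarily close to $K$. So the first number in (\ref{minimax}) is at least $u$, and the second is at most $u$. Neither is equal to $u$.

Call a point $z$ \emph{regular} if $X(z)\notin\Crit_X(I)$ for some box $I$ having $z$ in its interior.

\begin{lemma}\label{regular}
Almost surely, each level set contains at most one point that is not regular, and only countably many level sets contain one. For a prescribed $u$, almost surely all points of $Z_u$ are regular.
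\end{lemma}

\begin{proof}
Let $I_1,I_2$ be disjoint boxes in the same chart. By (B2), some $h\in\CM$ equals $0$ on $I_1$ and $1$ on $I_2$. For every $f$, the sets $\Crit_{f+sh}(I_1)$ and $\Crit_{f+sh}(I_2)$ intersect for only countably many $s$. The set of functions for which the two sets intersect is analytic, hence universally measurable. By Lemma \ref{line} with $\lambda=0$, almost surely $\Crit_X(I_1)\cap\Crit_X(I_2)=\emptyset$.

This holds for all such pairs at once. Two distinct points lie in the interiors of such a pair of boxes, which proves the first claim. The second holds because $\bigcup_I\Crit_X(I)$ is countable. For the third, apply Lemma \ref{line} to the event $u\in\Crit_X(I)$, with $h=1$ on $I$.
\end{proof}

\subsection{Local Connectedness}

From now on, fix a sample function for which the conclusions of Lemma \ref{regular} hold and $\sup_un(u)<\infty$ for all boxes and directions. Fix any level $u$ and write $Z=Z_u$. The rest of the argument is deterministic.

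\begin{lemma}\label{finite}
Let $E$ be compact, let $O\supset E$ be open, and let $\delta>0$.
\begin{itemize}
\item[(a)] There are finitely many connected subsets of $O\setminus Z$ such that every path in $E\setminus Z$ of diameter at least $\delta$ meets one of them.
\item[(b)] There are finitely many connected subsets of $O\cap Z$ such that every continuum in $E\cap Z$ of diameter at least $\delta$ meets one of them.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Cover $E$ by finitely many small cubes. By Section \ref{shell}, each path in question has a subpath crossing one of their shell boxes. These boxes can be taken inside $O$, and each has finitely many ridges at level $u$.

(b) Each continuum in question has a point at distance at least $\delta/3$ from the irregular point of $Z$, if there is one. By compactness and (T1), it is enough to prove the following. Let $I\subset O$ be a box with $u\notin\Crit_X(I)$, let $E'\subset{\rm int}\,I$ be compact, and let $\delta'>0$. Then only finitely many components of $Z\cap I$ contain a continuum that lies in $E'$ and has diameter at least $\delta'$.

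Let $K$ be such a component, and shadow the continuum with $\eta\to0$. By (a), the shadowing paths lie in a finite list of components of $I\setminus Z$, and this list does not depend on $K$. So the list contains a component $U$ on which $X>u$, and a component $W$ on which $X<u$, such that both $\overline U$ and $\overline W$ meet $K$.

We claim that the pair $(U,W)$ determines $K$. Suppose that another component $K'$ also meets $\overline U$ and $\overline W$. By (T2), $Z\cap I$ is a disjoint union of compact sets $Z'\supset K$ and $Z''\supset K'$. Choose a continuous $\theta:I\to[0,\pi]$ with $\theta=0$ on $Z'$ and $\theta=\pi$ on $Z''$. The function equal to $e^{i\theta}$ on $\{X\ge u\}$ and to $e^{-i\theta}$ on $\{X\le u\}$ is well defined and continuous on $I$. Since $I$ is simply connected, it can be written as $e^{i\Theta}$ with $\Theta$ real and continuous.

The function $\Theta$ is constant on $K$ and on $K'$. As $\Theta-\theta$ is constant on $\overline U$, we get $\Theta(K')-\Theta(K)=\pi$. As $\Theta+\theta$ is constant on $\overline W$, we get $\Theta(K')-\Theta(K)=-\pi$. This contradiction proves the claim.
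\end{proof}

\begin{proof}[Proof of Theorem \ref{top}(i)]
The finiteness statements follow from Lemma \ref{finite} and (T1).

Let $K$ be a nondegenerate component of $Z$, let $z\in K$, and let $O$ be a small open neighbourhood of $z$. Choose a closed ball $E\subset O$, centered at $z$, that does not contain $K$. By (T1), every point of $K$ in the concentric ball of half the radius lies on a continuum in $K\cap E$ that reaches $\partial E$. By Lemma \ref{finite}(b), these points are covered by finitely many closed connected subsets of $K\cap\overline O$. The union of those that contain $z$ is a connected neighbourhood of $z$ in $K$. Thus every point of $K$ has arbitrarily small connected neighbourhoods, and $K$ is locally connected.

For the closure of an excursion $U$, use paths in $U$ and Lemma \ref{finite}(a) in the same way. The points of $U$ near a given $z\in\overline U$ are covered by finitely many connected subsets of $U\cap O$, and we take their closures.
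\end{proof}

\subsection{The Two-Dimensional Case}

\begin{proof}[Proof of Theorem \ref{top}(ii)]
By Lemma \ref{regular}, it suffices to treat a regular point $z$ of a nondegenerate component $K$. Let $I$ be a box with $z\in{\rm int}\,I$ and $u\notin\Crit_X(I)$. The set $K\cap I$ contains no simple triod. By part (i) and (T4), $z$ has a neighbourhood in $K$ that is an arc or a Jordan curve. We must show that $z$ is not an endpoint.

Suppose it is. By (T6), there is a closed topological square $Q\subset{\rm int}\,I$, with coordinates in $[-1,1]^2$, such that $K\cap Q$ is the segment $J=[0,1]\times\{0\}$ and $z$ is the origin. Then $J$ is a component of $Z\cap Q$. Let $J_\eta$ be the open $\eta$-neighbourhood of $J$ in $Q$, in these coordinates. For small $\eta$ the set $Q\setminus J_\eta$ is connected, because $z$ is an endpoint.

By (T2), $J$ lies in a compact, relatively open subset $Z'$ of $Z\cap Q$ with $Z'\subset J_\eta$. The boundary in $Q$ of a small neighbourhood of $Z'$ avoids $Z$, lies in $J_\eta$, and separates $J$ from $Q\setminus J_\eta$. By (T3), a single continuum $\Gamma_\eta$ has the same three properties. The function $X-u$ has constant sign on $\Gamma_\eta$. We may assume that this sign is positive along a sequence $\eta\to0$.

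For each such $\eta$, shadow the segment $[1/4,3/4]\times\{0\}$ by a path in $\{X<u\}$, so closely that the path lies in the component of $Q\setminus\Gamma_\eta$ containing $J$. The component $W_\eta$ of $\{X<u\}\cap Q$ that contains this path avoids $\Gamma_\eta$. Hence $W_\eta\subset J_\eta$.

The paths can be taken in a fixed compact subset of ${\rm int}\,Q$, with diameters bounded below. By Lemma \ref{finite}(a), there are only finitely many distinct sets $W_\eta$. One of them is then contained in $J_\eta$ for arbitrarily small $\eta$, and so in $J$. This is impossible, since $X=u$ on $J$.

The last assertion of Theorem \ref{top} follows from Lemma \ref{regular}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) A nondegenerate component without an exceptional point is a compact connected one-dimensional manifold, that is, a Jordan curve.

Suppose that $K$ contains the exceptional point $z$. The components of $K\setminus\{z\}$ are one-dimensional manifolds, open in $K$ and closed in $\S^2\setminus\{z\}$. None is compact, because $K$ is connected. So each is a line whose two ends tend to $z$. Finitely many of them cover the part of $K$ outside any given neighbourhood of $z$. Thus $K$ is a bouquet.

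(ii) Each nondegenerate component is a connected one-dimensional manifold, closed in the quadrant. The sheet takes values on both sides of $u$, so $Z_u$ separates two points of some box. By (T3), it contains a nondegenerate continuum.

The outer boundary of a relatively compact excursion is a continuum in $Z_u$ that separates the plane. A continuum in a one-dimensional manifold is a point, an arc or a Jordan curve, and only the last separates the plane.

(iii) Take $T$ satisfying Condition (A), with $\alpha$ so large that $T$ is almost surely of class $C^m$ (see \cite{LS}). For each $n$, the field $f+T/n$ satisfies Condition (B), and the proof of (i) applies to it.
\end{proof}

\section{Regularity of Excursions and Curves: Proof of Theorem \ref{geo}}\label{secgeo}

Cover $\S^2$ by compact parts of the three charts. For dyadic $r$, consider the squares of the grid $r\Z^2$ that meet these parts. Let $\mathcal B_r$ consist of their shell boxes, together with the middle third of each shell box in the short direction. There are $O(r^{-2})$ such boxes, and all are to be crossed in the short direction.

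\medskip
{\it Step 1: Ridges at scale $r$.} Let $B\in\mathcal B_r$. Map $B$ affinely onto the unit square, and multiply $T$ by $r^{-H}$. By (\ref{vario}), the resulting field satisfies hypothesis (a) of Proposition \ref{key} with $\gamma=H/4$ and $A=C|\log r|^{1/2}$. By Lemma \ref{bump}, applied to a smooth step function multiplied by a cutoff at scale $r$, it satisfies (b) with $k=2$.

Let $w_0$ be the largest power of $1/5$ below $1/(10|\log r|)$. For small $r$ we have $w_0\le1/A$, and the probability in Proposition \ref{key} is $O(r^5)$. By the Borel--Cantelli lemma, almost surely, for all small dyadic $r$,
\begin{equation}\label{height}
\hbox{every ridge of every $B\in\mathcal B_r$ has height at least $cr^H|\log r|^{-6}$.}
\end{equation}
By (\ref{mod}), each such ridge then contains the intersection of $B$ with a disc of radius $r|\log r|^{-8/H}$ centered in $B$. Consequently,
\begin{equation}\label{count}
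\hbox{each $B\in\mathcal B_r$ has at most $|\log r|^{C}$ ridges at any one level.}
\end{equation}

\medskip
{\it Step 2: Proof of (i).} An excursion $U$ of small diameter $r$ contains a path that crosses a box of $\mathcal B_{r'}$, for some $r'$ comparable to $r$. So (\ref{height}) gives the lower bound. Since $T=u$ on $\partial U$, (\ref{mod}) gives the upper bound. It also shows that $U$ contains a cap of the stated radius around a point where $|T-u|$ is maximal.

\medskip
{\it Step 3: Arcs crossing a box.} Let $\sigma_1,\dots,\sigma_m$ be disjoint arcs in $Z_u$, each contained in a shell box $B\in\mathcal B_r$ and joining its two chosen faces. Let $B'$ be the middle third of $B$.

No continuum $K\subset Z_u\cap B'$ meets two of the arcs. Indeed, one of the two, say $\sigma_i$, avoids the exceptional point of Theorem \ref{top}. The continuum $K$ avoids the endpoints of $\sigma_i$. By Theorem \ref{top}(ii), $K\cap\sigma_i$ is then open and closed in $K$, so $K\subset\sigma_i$.

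Choose in each arc a subarc crossing $B'$, and order these subarcs from one side of $B'$ to the other. By (T2) and (T3), two consecutive subarcs are separated in $B'$ by a continuum that avoids $Z_u$. This continuum lies between them. It crosses $B'$, because each of the two chosen faces connects the two subarcs. We obtain $m-1$ distinct ridges of $B'$, and (\ref{count}) gives $m\le1+|\log r|^C$.

\medskip
{\it Step 4: Boxes meeting a level set.} We use the moment method of \cite{MP}. Let $(x_i)$ be a maximal $r$-separated subset of $\S^2$. Put $\eta=r^H|\log r|^2$ and
\[
\nu(v)=\#\{i:|T(x_i)-v|\le2\eta\}.
\]
Condition on the values of $T$ at fewer than $q$ of the points. By (\ref{slnd}), the conditional expectation of $\nu(v)$ is at most
\[
q+Cq\eta\max_j\sum_{i\ne j}d(x_i,x_j)^{-H}\le Cq\eta r^{-2}.
\]
Iterating gives $\E\,\nu(v)^q\le C_q(\eta r^{-2})^q$.

Fix $\varepsilon>0$ and take $q>4/\varepsilon$. Apply Markov's inequality, a union bound over $v\in\eta\Z$ with $|v|\le1/r$, and the Borel--Cantelli lemma. Together with (\ref{mod}), they show that almost surely, for all small dyadic $r$, each level set meets at most $C\eta r^{-2-\varepsilon}$ boxes of $\mathcal B_r$.

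\medskip
{\it Step 5: Proof of (ii).} Every arc of diameter at least $Cr$ has a subarc crossing a shell box in $\mathcal B_r$. By Steps 3 and 4, a level set contains at most $r^{-(2-H)-2\varepsilon}$ disjoint arcs of diameter at least $Cr$, for all small dyadic $r$.

Given a partition of a Jordan curve in a level set, split its arcs into three families of disjoint arcs and group them by diameter. The sum of the $p$-th powers of the diameters is then bounded independently of the partition, provided $p>2-H+2\varepsilon$. This passage from crossing counts to regularity follows \cite{AB}. Since $\varepsilon$ is arbitrary, the proof is complete. \ \rule{0.5em}{0.5em}

\section{Absence of Tangents: Proof of Theorem \ref{tan}}\label{sectan}

We work in a compact part of one stereographic chart. For $\theta\in(0,1/10)$, a unit vector $\tau$ and an integer $j_0$, let $F=F(\theta,\tau,j_0)$ be the set of points $z$ such that
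\begin{equation}\label{cone}
Z_{T(z)}\hbox{ meets the disc }B(z+2^{-j}\tau,\,2\theta2^{-j})\quad\hbox{for all }j\ge j_0 .
\end{equation}
For any given $\theta$, countably many such sets cover all points with a half-tangent. We are therefore free to choose $\theta$, independently of $\tau$ and $j_0$.

\subsection{The Case $2<\alpha<4$}

We show that $F$ is almost surely empty. Let $n\ge4j_0$, and let $x$ be a point of the grid of mesh $\theta2^{-n}$. For $j_0\le j\le n$ put $x_j=x+2^{-j}\tau$ and $s_j=\theta2^{-j}$. Let $s_j^HY_j$ be the oscillation of $T$ on $B(x_j,3s_j)$.

If $x$ is the grid point nearest to some $z\in F$, then all these discs meet the same level set. Hence
\begin{equation}\label{small}
|T(x_j)-T(x_{j+1})|\le s_j^H(Y_j+Y_{j+1}),\qquad j_0\le j<n .
\end{equation}

By (\ref{vario}) and chaining, $\E Y_j\le C$. The sum $\sum_jY_j$ is the supremum of the centered Gaussian variables $\sum_js_j^{-H}(T(a_j)-T(b_j))$, where $a_j,b_j\in B(x_j,3s_j)$. Put $\phi(y)=\min(y^{-H},y^{1-H})$. By (\ref{comp}) and $0<H<1$, the variance of each of these variables is at most
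\[
C\sum_\ell\frac1\ell\Big(\sum_j\phi(\ell s_j)\Big)^2\le C\sum_j\sum_\ell\frac{\phi(\ell s_j)}{\ell}\le Cn .
\]
Gaussian concentration gives $\P(\sum_jY_j>\lambda n)\le e^{-c\lambda^2n}$ for large $\lambda$, with constants independent of $\theta$.

If $\sum_jY_j\le\lambda n$, then $Y_j+Y_{j+1}\le8\lambda$ for at least $n/2$ indices $j$. By (\ref{slnd}), conditionally on $T(x_{j+1}),\dots,T(x_n)$, the event $|T(x_j)-T(x_{j+1})|\le8\lambda s_j^H$ has probability at most $C\lambda\theta^H$. Summing over the possible sets of indices, we find that (\ref{small}) has probability at most
\[
e^{-c\lambda^2n}+2^n(C\lambda\theta^H)^{n/2}.
\]
Choose $\lambda$ large and then $\theta$ small, so that this is at most $2\cdot8^{-n}$. There are $O(\theta^{-2}4^n)$ grid points. Letting $n\to\infty$ shows that $F=\emptyset$ almost surely.

\subsection{The Case $\alpha=4$}

We show that $F\cap Z_u$ almost surely has zero length. For a fixed point $x$, put
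\[
G_m=\nabla\sum_{\ell\le2^m}T_\ell(x),\qquad R_m=2^m\sup_{z,z'\in B(x,2^{2-m})}\big|T(z)-T(z')-G_m\cdot(z-z')\big|.
\]
By isotropy, and because the chart is conformal, the sequence $(G_m)$ is independent of $T(x)$ and has independent, rotationally symmetric increments. By Condition (A), each coordinate of $G_m-G_{m'}$ has variance comparable to $m-m'$.

We next bound $R_m$. The second derivatives of $\sum_{\ell\le2^m}T_\ell$ have variance at most $C\sum_{\ell\le2^m}\ell\le C4^m$. By (\ref{comp}), the increments of $\sum_{\ell>2^m}T_\ell$ have variance at most $C2^{-m}|z-z'|$. So on $B(x,2^{2-m})$ the field $2^m(T(z)-G_m\cdot z)$ has increments of variance at most $C2^m|z-z'|$. Chaining and concentration give
\begin{equation}\label{rem}
\P\big(R_m>t\mid T(x)\big)\le Ce^{-ct^2}\qquad\hbox{on the event }|T(x)|\le|u|+1 .
\end{equation}
Here we used that conditioning on $T(x)$ reduces variances and, on this event, changes the means of the increments by a bounded amount.

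Let $n=2^{2J+1}$ with $J$ large, and let $m_i=2^i$ for $J<i\le2J$. Suppose that $x$ is the point of the grid of mesh $2^{-n}$ nearest to some $z\in F\cap Z_u$. By (\ref{mod}) and (\ref{cone}),
\begin{equation}\label{crit}
|T(x)-u|\le n^22^{-n},\qquad|G_{m_i}\cdot\tau|\le2\theta|G_{m_i}|+R_{m_i}\quad(J<i\le2J).
\end{equation}
The first event has probability at most $Cn^22^{-n}$. We estimate the second conditionally on $T(x)$.

By (\ref{rem}), all the inequalities $R_{m_i}\le\theta\sqrt{m_i}$ hold, except with probability $CJ\exp(-c\theta^22^J)$. The vectors $G_{m_i}/\sqrt{m_i}$ have geometrically decaying correlations. So, for large $\lambda$, Gaussian concentration gives $\sum_i|G_{m_i}|/\sqrt{m_i}\le\lambda J$, except with probability $e^{-c\lambda^2J}$.

Outside these two exceptional events, (\ref{crit}) forces $|G_{m_i}\cdot\tau|\le5\lambda\theta\sqrt{m_i}$ for at least $J/2$ indices $i$. Given the earlier vectors, each such inequality has probability at most $C\lambda\theta$. The conditional probability of the second event in (\ref{crit}) is thus at most
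\[
CJ\exp(-c\theta^22^J)+e^{-c\lambda^2J}+2^J(C\lambda\theta)^{J/2}.
\]
Choose $\lambda$ large and then $\theta$ small, so that this is at most $n^{-3}$ for large $J$.

The expected number of grid points satisfying (\ref{crit}) is then $O(2^n/n)$. Almost surely, for all large $J$, the discs of radius $2^{-n}$ around these points cover $F\cap Z_u$. By Fatou's lemma, the one-dimensional Hausdorff measure of $F\cap Z_u$ is zero. Finally, a rectifiable arc has a tangent on a set of positive length, so $Z_u$ contains no such arc. \ \rule{0.5em}{0.5em}

\section{Appendix}

We list the facts from topology that were used above. They can be found in \cite{Kur,Nad,Why}; (T5) is the theorem of \cite{Moo}.

\begin{itemize}
\item[(T1)] Let $K$ be a closed connected subset of $M$, and let $E$ be a compact ball that does not contain $K$. Then every component of $K\cap E$ meets $\partial E$.

\item[(T2)] Every neighbourhood of a component of a compact metric space contains an open and closed set that contains the component.

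\item[(T3)] If a closed subset of a square separates two points of the square, then one of its components separates them.

\item[(T4)] In a connected, locally connected, locally compact metric space, every point has arbitrarily small neighbourhoods that are locally connected continua. A nondegenerate locally connected continuum that contains no simple triod is an arc or a Jordan curve.

\item[(T5)] Every family of pairwise disjoint simple triods in the plane is countable.

\item[(T6)] Every arc in the plane is mapped onto a straight segment by some homeomorphism of the plane.
\end{itemize}

\end{document}
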